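\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\del}{\partial}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title{Real Linear Series on Calogero-Moser Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

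\maketitle

\section{Introduction}
A general curve of genus $n=(r+1)(n-d+r)$ carries finitely many linear series of degree $d$ and dimension $r$, and their number was found by Castelnuovo. When the curve is real, one may ask how many of these series are real. On a rational curve with $n$ cusps they form a fiber of the Wronski map \cite{EH}, and the answer is given by the conjecture of B.~and M.~Shapiro, proved in \cite{EG} for pencils and in \cite{MTV1, MTV2} in general: if the cusps are real, then all the series are real and distinct. For smooth curves the question is more delicate. Even a curve with the maximal number of ovals can fail to have this property, as a genus four curve with five ovals on an ellipsoid shows.

In this paper we prove a Shapiro-Shapiro theorem for \emph{smooth} curves of every genus. The role of the curves with real cusps is played by the spectral curves of the real elliptic Calogero-Moser (CM) particle system. We show that on every smooth such curve, all solutions of every zero-dimensional Brill-Noether problem, with or without ramification at the marked point, are real and distinct. We also characterize these curves by a real-rootedness condition, and use it to write down an example over $\Q$ in each genus.

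The paper is arranged as follows. Section \ref{review} recalls the geometry of CM curves. Section \ref{dunkl} proves a reality theorem for particles, Section \ref{real section} converts it into a reality theorem for line bundles, and Section \ref{BN section} treats Brill-Noether loci. We now describe the results of each in turn.

\subsection{Calogero-Moser Curves}
Fix a rectangular lattice $\Lambda=\Z\omega+\Z i\omega'$, with $\omega,\omega'>0$. The real locus of $E=\C/\Lambda$ consists of two circles: the image $C_0$ of $\R$, which contains the origin $o$, and the image $C_1$ of $\R+i\omega'/2$. To a monic polynomial $H$ of degree $n\geq 1$ we attach
\begin{equation}\label{R formula}
R_H(z,\xi)=\exp\Big(-\sum_{j\geq 2}\frac{(-1)^j}{j!}\,\wp^{(j-2)}(z)\,\del_\xi^j\Big)H(\xi).
\end{equation}
This is a monic polynomial in $\xi$ whose coefficients are elliptic functions of $z$. The equation $R_H=0$ defines a cover $\pi:\Gamma_H\to E$ of degree $n$ and arithmetic genus $n$, with a marked point $P$ over $o$. These are the spectral curves of $n$ CM particles on $E$ \cite{Kr, TV, DP}. In Section \ref{review} we recall how a line bundle on $\Gamma_H$ determines the positions and momenta of the particles.

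\subsection{Dunkl Matrices}
A configuration of particles with distinct positions $q_i$ and momenta $p_i$ has a spectral polynomial $H_{q,p}$, whose coefficients are the CM hamiltonians. In our normalization, the usual repulsive system on a circle has imaginary positions and real momenta. We call such a configuration \emph{physical}. Section \ref{dunkl} compares it with configurations whose positions are real.

\begin{thm}[Theorem \ref{momenta}]
Let $(q,p)$ be physical and let $x_1,\dots,x_n$ be distinct real points of $E$. Then every solution $y\in\C^n$ of the equation $H_{x,y}=H_{q,p}$ is real.
\end{thm}

The proof exhibits the solutions as the joint eigenvalues of commuting self-adjoint matrices of size $n!$, obtained from the classical elliptic Dunkl operators of \cite{BFV}. The unknown configuration enters through the dynamical parameters of these operators.

\subsection{Real Curves and Real Line Bundles}
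We call a real polynomial $H$, and its curve $\Gamma_H$, \emph{hyperbolic} if $R_H(z,\cdot)$ has $n$ distinct real roots for every $z\in C_1$. In Section \ref{real section} we show that the hyperbolic curves are exactly the smooth spectral curves of physical configurations (Proposition \ref{hyperbolic is physical}).

Let $\cL_x$, for $x\in E$, denote the line bundles of degree zero on $E$. The \emph{positions} of a line bundle $M$ of degree $n-1$ on $\Gamma_H$ are the $n$ points $x$ for which $M\otimes\pi^*\cL_{-x}$ lies on the theta divisor.

\begin{thm}[Theorem \ref{bundles}]
On a hyperbolic curve, a line bundle of degree $n-1$ all of whose positions are real is itself real.
\end{thm}

\subsection{Real Brill-Noether Theory}
Section \ref{BN section} contains the main result. A partition $\lambda$ determines a pointed Brill-Noether locus $W^\lambda\subset\Pic^{n-1}(\Gamma_H)$, and rectangular partitions give the classical loci $W^r_d$. Let $f^\lambda$ be the number of standard Young tableaux of shape $\lambda$.

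\begin{thm}[Theorem \ref{main} and Corollary \ref{example}]
Let $\Gamma$ be a hyperbolic CM curve of genus $n$.
\begin{enumerate}
\item For every partition $\lambda$ of $n$, the scheme $W^\lambda$ is reduced and consists of $f^\lambda$ real points.
\item In particular, if $n=(r+1)(n-d+r)$, then $\Gamma$ carries exactly
$$n!\prod_{i=0}^r\frac{i!}{(n-d+r+i)!}$$
linear series of degree $d$ and dimension $r$, and all of them are real.
\item The curve given by $\wp'^2=4\wp^3-4\wp$ and $H(\xi)=\prod_{j=1}^n(\xi-8nj)$ is hyperbolic. It is defined over $\Q$, and its series in {\rm (2)} are defined over totally real number fields.
\end{enumerate}
\end{thm}

We also obtain information on the loci of positive dimension (Corollary \ref{positive dim}).

\subsection{Relation to Earlier Work}
Horozov and Yakimov \cite{HY} related the Shapiro conjecture to the real locus of the rational CM space. Mukhin, Tarasov and Varchenko proved reality theorems for discrete Wronskians with real step \cite{MTV3} and with imaginary step \cite{MTV4}, which may be read as statements about certain rational nodal curves. These results belong to the rational and trigonometric degenerations of the CM system. The present paper settles the remaining elliptic case, in which the curves are smooth. We have not found this case stated as a conjecture. The strategy of deducing reality from self-adjointness is that of \cite{MTV1}. A different extension to higher genus, in which the hypothesis concerns the critical points of a given function, was proposed in \cite{ESS} and is not considered here.

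Smooth real curves on which all of Castelnuovo's series are real can be obtained by smoothing a suitable singular curve; see \cite{Os, CC}, and \cite{So} for the Schubert calculus involved. That method gives an unspecified neighborhood of the boundary of the moduli space. To our knowledge there was no criterion of this kind for a given smooth curve of arbitrary genus, and no explicit example in every genus. Over $\C$, the Brill-Noether generality of CM curves is due to Treibich \cite{Tr} and, in pointed form, to Farkas and Tarasca \cite{FT}. Explicit Brill-Noether general curves over $\Q$ are constructed in \cite{ABFS, FT}.

\section{Review of Calogero-Moser Curves}\label{review}

The material of this section is known \cite{Kr, TV, DP, BN}. We include short proofs in order to fix normalizations.

\subsection{Elliptic Functions}
Let $\sigma,\zeta,\wp$ be the Weierstrass functions of $\Lambda$, and write $\zeta(z+\ell)=\zeta(z)+\eta(\ell)$ for $\ell\in\Lambda$. All of these commute with complex conjugation. The function
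$$\Phi(x,z)=\frac{\sigma(x+z)}{\sigma(x)\sigma(z)}$$
is symmetric and odd, and $\Phi(x,z)-1/x-1/z$ is holomorphic near $(0,0)$. It satisfies
\begin{equation}\label{Phi}
\Phi(x,z+\ell)=e^{\eta(\ell)x}\Phi(x,z),\qquad \Phi(x,z)\Phi(-x,z)=\wp(z)-\wp(x),
\end{equation}
as well as the three-term identity
\begin{equation}\label{Fay}
\Phi(x,z)\Phi(x',z')=\Phi(x-x',z)\Phi(x',z+z')+\Phi(x'-x,z')\Phi(x,z+z').
\end{equation}

Let $\cL_x$ be the line bundle on $E$ whose sections are the functions with $f(z+\ell)=e^{\eta(\ell)x}f(z)$. The map $x\mapsto\cL_x$ induces an isomorphism $E\to\Pic^0(E)$. For $x\notin\Lambda$ the bundle $\cL_x$ has no nonzero sections, and $H^0(\cL_x(o))$ is spanned by $\Phi(x,\cdot)$.

An elliptic function with at most one simple pole is constant. In particular, no entire function satisfies $f(z+\ell)=f(z)+c\,\eta(\ell)$ with $c\neq 0$, as one sees by subtracting $c\,\zeta$.

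\subsection{Curves on the Serre Surface}
Let $S$ be the quotient of $\C\times{\mathbf P}^1$ by the action $(z,k)\mapsto(z+\ell,k+\eta(\ell))$ of $\Lambda$. It is a ruled surface $\pi:S\to E$, and the section $E_\infty=\{k=\infty\}$ has self-intersection zero. The function $\xi=k-\zeta(z)$ is meromorphic on $S$.

Let $B\cong\C^n$ be the space of monic polynomials of degree $n$. For a polynomial $H$ put
$$F_H(z,k)=\sigma(z-\del_k)H(k)=\sum_j\frac{(-1)^j}{j!}\sigma^{(j)}(z)H^{(j)}(k).$$
By the quasi-periodicity of $\sigma$, the function $F_H/\sigma(z)$ is $\Lambda$-invariant. In the coordinates $(z,\xi)$ it is the function $R_H$ of \eqref{R formula}. We recover $H$ from
\begin{equation}\label{recover}
\del_zF_H(0,k)=\sigma'(-\del_k)H(k),
\end{equation}
the operator on the right being invertible because $\sigma'(0)=1$.

Conversely, let $F$ be entire in $z$ and polynomial in $k$, with $F/\sigma$ invariant. The leading coefficient of $F/\sigma$ is elliptic with at most one simple pole, hence constant. Induction on the degree shows that $F=F_H$ for some $H$.

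\begin{defn}
The \emph{CM curve} of $H\in B$ is the closure $\Gamma_H\subset S$ of the zero divisor of $F_H$. Its marked point is $P=(0,\infty)$.
\end{defn}

\begin{lemma}\label{curve}
The curve $\Gamma_H$ is integral of arithmetic genus $n$, and finite of degree $n$ over $E$. It meets $E_\infty$ only at $P$. At this point it is smooth, and both $z$ and $1/k$ are local coordinates.
\end{lemma}

\begin{proof}
The leading term of $F_H$ is $\sigma(z)k^n$, and that of $F_H(0,k)$ is $-nk^{n-1}$. This proves finiteness and the assertions about $P$. If a component of degree $m$ missed $E_\infty$, the sum of its $k$-coordinates over $z$ would be an entire function with $f(z+\ell)=f(z)+m\eta(\ell)$, which is impossible. So every component passes through the smooth point $P$, and $\Gamma_H$ is integral. The function $R_H$ shows that $\Gamma_H\sim nE_\infty+\pi^{-1}(o)$, and the form $dz\wedge dk$ shows that $K_S=-2E_\infty$. Adjunction gives the genus.
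\end{proof}

\subsection{From Line Bundles to Higgs Fields}

\begin{defn}
A \emph{CM pair} $(V,L)$ consists of a vector bundle $V$ on $E$ of rank $n$ and degree zero, and a map $L:V\to V(o)$ such that $\Res_oL+\Id$ has rank one.
\end{defn}

For a CM pair, $L+\zeta$ has a simple pole with residue of rank one. Hence $\sigma(z)\det(k-\zeta(z)-L(z))$ is entire, and
$$\det(\xi-L(z))=R_H(z,\xi)$$
for a unique $H\in B$, the \emph{spectral polynomial} of the pair. The following is the spinless case, for smooth spectral curves, of the correspondence between sheaves on $S$ and framed Higgs bundles in \cite[Section 4]{BN}; see also \cite{TV}.

\begin{prop}\label{dictionary}
Suppose that $\Gamma=\Gamma_H$ is smooth. Then $M\mapsto(\pi_*M,\xi)$ is a bijection from $\Pic^{n-1}(\Gamma)$ to the set of isomorphism classes of CM pairs with spectral polynomial $H$. It is compatible with holomorphic families and with complex conjugation.
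\end{prop}

\begin{proof}
If $M$ has degree $n-1$, then $V=\pi_*M$ has Euler characteristic zero, and so has degree zero. Near $o$ it is the direct sum of a line bundle coming from the branch at $P$, on which $k$ has a simple pole, and a bundle on which $k$ is regular. So $(V,\xi)$ is a CM pair.

Conversely, let $(V,L)$ have spectral polynomial $H$. Away from $o$, the Cayley-Hamilton theorem makes $V$ a $\pi_*\Oo_\Gamma$-module. Near $o$ put $A=L+\zeta$. The function $\tr L$ is constant, so the rank one matrix $\Res_oA$ has trace $n$. Thus $zA$ is holomorphic, and its value at $o$ is $n$ times a projection of rank one. The corresponding spectral decomposition $V=V_1\oplus V_0$ extends to a neighborhood of $o$, and $A$ is regular on $V_0$. Then $V_1$ is a module over the branch at $P$, and $V_0$ is a module over the rest of $\Gamma$. Hence $V=\pi_*M$ for a torsion-free sheaf $M$ of rank one with $\chi(M)=0$. The two constructions are mutually inverse, work with holomorphic parameters, and commute with conjugation.
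\end{proof}

\subsection{Particles}
A \emph{configuration} is a point $(q,p)\in\C^n\times\C^n$ such that the $q_i$ are distinct modulo $\Lambda$. It gives a CM pair on the bundle $\bigoplus\cL_{q_i}$, by Krichever's Lax matrix \cite{Kr}:
$$L_{q,p}(z)_{ii}=p_i,\qquad L_{q,p}(z)_{ij}=\Phi(q_i-q_j,z)\quad(i\neq j).$$
We write $H_{q,p}$ for its spectral polynomial and $R_{q,p}=\det(\xi-L_{q,p}(z))$. These are unchanged if we permute the particles or translate a position by $\Lambda$. Transposing the matrix gives
\begin{equation}\label{transpose}
H_{-q,p}=H_{q,p}.
\end{equation}
Expanding the determinant and using \eqref{recover}, we find that for fixed $q$,
\begin{equation}\label{leading}
H_{q,p}(k)=\prod_i(k-p_i)+\big(\text{terms of total degree less than $n$ in $k$ and $p$}\big).
\end{equation}
Hence $p\mapsto H_{q,p}$ is a finite flat map of degree $n!$.

\subsection{Positions of a Line Bundle}
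Let $(\Gamma,P)$ be a smooth pointed curve of genus $n\geq 1$, and let $\Theta\subset\Pic^{n-1}(\Gamma)$ be the theta divisor. A line bundle $M$ of degree $n-1$ determines a partition $\lambda(M)$, with parts
$$\lambda_j(M)=j-\min\{m: h^0(M(mP))\geq j\}.$$
Let $U\in H^1(\Gamma,\Oo)$ be the class of a principal part with a simple pole at $P$. We use the following formula of Fay and Segal-Wilson.

\begin{thm}[{\cite[Proposition 8.6 and Section 9]{SW}, \cite{BV}}]\label{vanishing}
The pullback of $\Theta$ by the map $\C\to\Pic^{n-1}(\Gamma)$, $t\mapsto M+tU$, is a divisor. Its multiplicity at $t=0$ is $|\lambda(M)|$.
\end{thm}

Now let $\Gamma$ be a smooth CM curve. The space $H^1(E,\Oo)$ is spanned by the class of the principal part of $\zeta$ at $o$. Since $\xi=k-\zeta$ is a global meromorphic function on $\Gamma$, the pullback of this class equals the class of the principal part of $k$. That is a nonzero multiple of $U$. So $x\mapsto\pi^*\cL_{-x}$ is the one-parameter subgroup in the direction $U$, and Theorem \ref{vanishing} allows the following definition.

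\begin{defn}
The \emph{position divisor} $\nu(M)$ of $M\in\Pic^{n-1}(\Gamma)$ is the pullback of $\Theta$ to $E$ by the map $x\mapsto M\otimes\pi^*\cL_{-x}$.
\end{defn}

\begin{prop}\label{positions}
\mbox{}
\begin{enumerate}
\item The bundle $\pi_*M$ is an iterated extension of line bundles $\cL_{x_1},\dots,\cL_{x_n}$, and $\nu(M)=\sum [x_a]$. The multiplicity of $o$ in $\nu(M)$ is $|\lambda(M)|$.
\item The morphism $\nu:\Pic^{n-1}(\Gamma)\to\Sym^nE$ is finite and open.
\item If the $x_a$ are distinct in $E$, then the CM pair of $M$ is that of a configuration $(x,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $V=\pi_*M$. For general $x$ the bundle $V\otimes\cL_{-x}$ has no cohomology. So $V$ is semistable of degree zero, and by Atiyah's classification it has a filtration as stated. The divisor $\nu(M)$ is defined by the determinant of cohomology of the family $V\otimes\cL_{-x}$, which is multiplicative in exact sequences. The last assertion is Theorem \ref{vanishing}.

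(2) A curve contracted by $\nu$ would be disjoint from some translate of the ample divisor $\Theta$. So $\nu$ is a finite morphism between smooth varieties of dimension $n$, and is therefore open in the classical topology.

(3) In this case $V=\bigoplus\cL_{x_a}$. The diagonal entries of $L$ are constants $y_a$, and the other entries have the form $c_{ab}\Phi(x_a-x_b,z)$. Setting $c_{aa}=1$, we have $(c_{ab})=\Res_oL+\Id$. This matrix has rank one, so $c_{ab}=u_a/u_b$ for some nonzero $u_a$. Rescaling the summands makes every $c_{ab}$ equal to $1$.
\end{proof}

\section{Dunkl Matrices}\label{dunkl}

In this section we solve the equation $H_{x,y}=H_{q,p}$ for $y$ by linear algebra. We fix a configuration $(q,p)$, and let $x\in\C^n$ have entries distinct modulo $\Lambda$.

\subsection{Commuting Matrices}
Let $s_{ab}\in S_n$ denote the transposition of $a$ and $b$.

\begin{defn}
The \emph{Dunkl matrices} $D_a=D_a(x)$, for $1\leq a\leq n$, act on functions $v:S_n\to\C$ by $D_a=m_a+\sum_{b\neq a}r_{ab}$, where
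$$(m_av)(w)=p_{w(a)}v(w),\qquad (r_{ab}v)(w)=\Phi(q_{w(a)}-q_{w(b)},\,x_a-x_b)\,v(ws_{ab}).$$
\end{defn}

These are the classical limits of the elliptic Dunkl operators of \cite{BFV}, restricted to the $S_n$-orbit of $(q,p)$.

\begin{lemma}[\cite{BFV}]\label{commute}
The matrices $D_a$ commute with one another.
\end{lemma}

\begin{proof}
We have $r_{ba}=-r_{ab}$. Moreover $r_{ab}$ commutes with $m_a+m_b$, and with $m_c$ and $r_{cd}$ when $c,d\notin\{a,b\}$. It follows that
$$[D_a,D_b]=\sum_{c\neq a,b}(J_{abc}-J_{cba}),\qquad J_{abc}=r_{ab}r_{bc}+r_{bc}r_{ca}+r_{ca}r_{ab}.$$
Fix $w$, and abbreviate $q_{ab}=q_{w(a)}-q_{w(b)}$ and $x_{ab}=x_a-x_b$. Then $(J_{abc}v)(w)$ is the product of $v(ws_{ab}s_{bc})$ with
$$\Phi(q_{ab},x_{ab})\Phi(q_{ac},x_{bc})+\Phi(q_{bc},x_{bc})\Phi(q_{ba},x_{ca})+\Phi(q_{ca},x_{ca})\Phi(q_{cb},x_{ab}).$$
This sum vanishes, by \eqref{Fay} applied to its first term and the oddness of $\Phi$.
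\end{proof}

For $\ell=(\ell_1,\dots,\ell_n)\in\Lambda^n$, let $G_\ell$ be the diagonal matrix whose entry at $w$ is $\exp\sum_c\eta(\ell_c)q_{w(c)}$. Equation \eqref{Phi} gives
\begin{equation}\label{gauge}
D_a(x+\ell)=G_\ell\, D_a(x)\,G_\ell^{-1}.
\end{equation}

\subsection{The Joint Spectrum}
Since $R_{x,y}$ is a polynomial in $y$, we may substitute the commuting matrices $D_a$ for the $y_a$. This substitution, and its study through the poles in $x$, come from Etingof, Felder, Ma and Veselov \cite{EFMV}; see also \cite{Ch}. We prove the exact form that we need.

\begin{prop}\label{substitution}
For all $z\notin\Lambda$ and all $\xi$, we have $R_{x,D(x)}(z,\xi)=R_{q,p}(z,\xi)\Id$.
\end{prop}

\begin{proof}
Fix $z$ and $\xi$, and denote the left side by $T(x)$. We first show that $T$ is entire. By \eqref{gauge} and Hartogs' theorem, it suffices to work near a general point of a hyperplane $x_a=x_b$. There we use the coordinate $\epsilon=x_a-x_b$, keeping $x_a+x_b$ and the other $x_c$ as parameters.

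Let $s$ be the involution $(sv)(w)=v(ws_{ab})$. Then $D_a=\epsilon^{-1}s+K(\epsilon)$ with $K$ regular. The definition gives $D_b(\epsilon)=sD_a(-\epsilon)s=-\epsilon^{-1}s+sK(-\epsilon)s$, and so
$$D_aD_b+\epsilon^{-2}=\epsilon^{-1}\big(K(-\epsilon)-K(\epsilon)\big)s+K(\epsilon)sK(-\epsilon)s.$$
Hence the following matrices are regular at $\epsilon=0$:
\begin{equation}\label{regular list}
D_aD_b+\epsilon^{-2},\qquad D_a+D_b,\qquad \epsilon D_a,\qquad D_c\quad(c\neq a,b).
\end{equation}

Next expand the determinant in its $a$th and $b$th diagonal entries:
$$R_{x,y}=(\xi-y_a)(\xi-y_b)N+(\xi-y_a)N_a+(\xi-y_b)N_b+N_{ab}.$$
The four coefficients are polynomials in the remaining $y_c$. Here $N$ is independent of $\epsilon$, while $N_a$ and $N_b$ are regular and agree at $\epsilon=0$. The only double pole in $N_{ab}$ comes from the term $-\Phi(\epsilon,z)\Phi(-\epsilon,z)N$, whose leading part is $\epsilon^{-2}N$. Also $N_{ab}$ is even in $\epsilon$, since exchanging $x_a$ and $x_b$ does not change it. So $N_{ab}-\epsilon^{-2}N$ is regular. Now write
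\begin{align*}
R_{x,y}={}&\big((\xi-y_a)(\xi-y_b)+\epsilon^{-2}\big)N+(2\xi-y_a-y_b)N_b\\
&+\epsilon(\xi-y_a)\,\frac{N_a-N_b}{\epsilon}+(N_{ab}-\epsilon^{-2}N).
\end{align*}
This expresses $T$ as a polynomial in the matrices \eqref{regular list} with regular coefficients. So $T$ is entire.

By \eqref{gauge}, the matrix entry $T_{w,w'}$ is, as a function of $x_a$, a section of $\cL_{q_{w(a)}-q_{w'(a)}}$. Therefore the off-diagonal entries of $T$ vanish and the diagonal entries are constant. To evaluate $T_{w,w}$, take $x_a=-q_{w(a)}$ for all $a$. Since $\Phi(u,-u)=0$, row $w$ of $D_a$ then vanishes except for its diagonal entry $p_{w(a)}$. Thus $T_{w,w}=R_{-q\circ w,\,p\circ w}$, which is $R_{q,p}$ by \eqref{transpose}.
\end{proof}

\begin{corollary}\label{eigenvalues}
If $H_{x,y}=H_{q,p}$, then $y_a$ is an eigenvalue of $D_a(x)$ for every $a$.
\end{corollary}

\begin{proof}
Fix $q$ and $x$, and let $p$ vary. We claim that
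$$\det(t-D_a)=\prod_{y}(t-y_a),$$
where $y$ runs over the $n!$ solutions of $H_{x,y}=H_{q,p}$, counted with multiplicity. Both sides are polynomial in $p$, since $y\mapsto H_{x,y}$ is finite and flat. So it is enough to prove the claim for $p$ in a nonempty open set.

Choose $c,p^0\in\C^n$ such that the $n!$ numbers $\sum_bc_bp^0_{w(b)}$ are distinct. The $r_{ab}$ do not depend on $p$. So for $p$ near a large multiple of $p^0$, the matrix $\sum c_bD_b$ has simple spectrum. By Lemma \ref{commute}, the $D_b$ then have $n!$ distinct joint eigenvalues. These are solutions by Proposition \ref{substitution}, and hence are all of the solutions.
\end{proof}

\subsection{Reality of Momenta}

\begin{defn}
A configuration $(q,p)$ is \emph{physical} if $q\in(i\R)^n$ and $p\in\R^n$.
\end{defn}

\begin{thm}\label{momenta}
Let $(q,p)$ be physical, and let $x_1,\dots,x_n$ represent distinct points of $E(\R)$. If $H_{x,y}=H_{q,p}$, then $y\in\R^n$.
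\end{thm}

\begin{proof}
For imaginary $u$ we have $\overline{\Phi(-u,z)}=\Phi(u,\bar z)$. So the conjugate transpose of $D_a(x)$ is $D_a(\bar x)$. By hypothesis $\bar x=x+\ell$, with each $\ell_c\in\Lambda\cap i\R$. The numbers $\eta(\ell_c)$ and $q_j$ are imaginary, so the diagonal matrix $G_\ell$ is positive definite. Equation \eqref{gauge} now reads $D_a^*G_\ell=G_\ell D_a$. Thus $D_a$ is self-adjoint for the inner product defined by $G_\ell$, and its eigenvalues are real. Corollary \ref{eigenvalues} completes the proof.
\end{proof}

\begin{remark}[Gaudin Hamiltonians]
Replace $\Phi(u,z)$ by its rational limit $1/u+1/z$, and let the $q_j$ move far apart. Then $D_a$ becomes $m_a+\sum_b s_{ab}/(x_a-x_b)$. These are the Gaudin hamiltonians underlying the reality theorem for quasi-exponentials in \cite{MTV3}.
\end{remark}

\section{Real Curves and Real Line Bundles}\label{real section}

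The involution $(z,k)\mapsto(\bar z,\bar k)$ is a real structure on $S$. For $H\in B(\R)$ it preserves $\Gamma_H$ and fixes $P$. A line bundle on $\Gamma_H$ is \emph{real} if it is isomorphic to its conjugate. Because $P$ is a real point, such a bundle is defined over $\R$.

\subsection{Real Fibers and Ramification}
We will use twice a local form of a known fact; see \cite{KS} for the global statement.

\begin{lemma}\label{unramified}
Let $f$ be a holomorphic map between complex manifolds of the same dimension, commuting with given real structures. Let $a$ be a real point which is isolated in its fiber. Suppose that every point near $a$ with real image is real. Then $df_a$ is invertible.
\end{lemma}

\begin{proof}
Choose coordinates centered at $a$ and $f(a)$ in which the real structures are standard, and call those on the source $t_1,\dots,t_m$. Restrict $f$ to a finite branched cover of small neighborhoods with $f^{-1}(0)=\{0\}$. The trace $\tau$ of $\sum t_j^2$ is a holomorphic function on the target. It vanishes at $0$ and is nonnegative at real points, so it vanishes to second order. For real $t$ we get $|t|^2\leq\tau(f(t))\leq C|f(t)|^2$. So the real matrix $df_a$ is injective.
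\end{proof}

\subsection{Hyperbolic Curves}

\begin{defn}
A polynomial $H\in B(\R)$, or its curve $\Gamma_H$, is \emph{hyperbolic} if $R_H(z,\cdot)$ has $n$ distinct real roots for every $z\in C_1$.
\end{defn}

Since $C_1$ is compact, the hyperbolic polynomials form an open subset of $B(\R)$.

\begin{lemma}\label{smooth}
A hyperbolic curve is smooth.
\end{lemma}

\begin{proof}
The roots, taken in increasing order, trace out $n$ smooth ovals over $C_1$. The normalization has a further oval through $P$. By Harnack's inequality its genus is at least $n$, which is the arithmetic genus of $\Gamma_H$.
\end{proof}

\begin{prop}\label{hyperbolic is physical}
A polynomial $H\in B$ is hyperbolic if and only if $\Gamma_H$ is smooth and $H=H_{q,p}$ for a physical configuration $(q,p)$.
\end{prop}

\begin{proof}
By \eqref{transpose}, the map $(q,p)\mapsto H_{q,p}$ intertwines the involution $(q,p)\mapsto(-\bar q,\bar p)$ with conjugation. So the set $B^+$ of spectral polynomials of physical configurations lies in $B(\R)$.

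Let $(q,p)$ be physical and let $z$ represent a point of $C_1$, so that $\bar z=z+\ell$ with $\ell$ imaginary. The Lax matrix satisfies $L(z)^*=L(\bar z)=GL(z)G^{-1}$, where $G=\operatorname{diag}(e^{\eta(\ell)q_j})$ is positive definite. So its eigenvalues are real. If the spectral curve is smooth, Lemma \ref{unramified} applied to $\pi$ shows that they are distinct. This proves one implication. For the other we establish three properties of $B^+$.

\emph{The set $B^+$ is closed.} By \eqref{Phi},
$$\tr L_{q,p}(z)^2-n(n-1)\wp(z)=\sum_jp_j^2-\sum_{j\neq l}\wp(q_j-q_l).$$
The left side is a continuous function of $H_{q,p}$. On the imaginary axis $-\wp$ is real and bounded below, and it tends to $+\infty$ at the lattice points. So the right side is a proper function on the space of physical configurations modulo periods, and the map from this space to $B(\R)$ is proper.

\emph{If $H\in B^+$ and $\Gamma_H$ is smooth, then $H$ is interior to $B^+$ in $B(\R)$.} Write $H=H_{q,p}$. Proposition \ref{dictionary} gives a holomorphic map from a neighborhood of $(q,p)$ in $\C^{2n}$ to the relative Picard variety of the family of smooth CM curves. The target is a manifold of dimension $2n$, submersive over $B$. The map is locally injective: the bundle $\bigoplus\cL_{q_j}$ determines the positions, and its automorphisms are diagonal, so they preserve the diagonal entries of $L$. The map is therefore a local isomorphism. So $(q,p)\mapsto H_{q,p}$ is a submersion, and so is its restriction to the real loci.

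\emph{For $H\in B(\R)$, the polynomial $H_t=e^{-t\del_k^2}H$ lies in $B^+$ for large $t$.} As $t\to\infty$, the polynomial $t^{-n/2}H_t(\sqrt t\,k)$ tends to the Hermite polynomial $e^{-\del_k^2}k^n$, which has distinct real roots. Fix imaginary positions $q$. By \eqref{leading}, the real polynomial maps
$$\R^n\to B(\R),\qquad p\mapsto t^{-n/2}H_{q,\sqrt t\,p}(\sqrt t\,k)$$
tend coefficientwise to $p\mapsto\prod(k-p_j)$. The limit is a local diffeomorphism wherever the $p_j$ are distinct. The implicit function theorem gives the assertion.

Now let $H$ be hyperbolic. We have $R_{H_t}=e^{-t\del_\xi^2}R_H$. It is classical that for $t\geq 0$ this operator preserves the property of having distinct real roots. So every $H_t$ with $t\geq 0$ is hyperbolic, and its curve is smooth by Lemma \ref{smooth}. The set of $t\in[0,\infty)$ with $H_t\in B^+$ is therefore closed, open and nonempty. It contains $0$.
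\end{proof}

\subsection{Reality of Line Bundles}

\begin{thm}\label{bundles}
Let $\Gamma_H$ be hyperbolic and let $M\in\Pic^{n-1}(\Gamma_H)$. If $\nu(M)$ is supported on $E(\R)$, then $M$ is real.
\end{thm}

\begin{proof}
Suppose first that $\nu(M)$ is reduced. By Proposition \ref{positions}, the CM pair of $M$ is that of a configuration $(x,y)$ with $H_{x,y}=H$ and with all positions in $E(\R)$. By Proposition \ref{hyperbolic is physical} and Theorem \ref{momenta}, $y$ is real. The conjugate bundle therefore corresponds to $(\bar x,y)=(x+\ell,y)$, for some $\ell\in\Lambda^n$. By the Legendre relation and \eqref{Phi}, the matrix $\operatorname{diag}(e^{\eta(\ell_a)z})$ is an isomorphism between the two CM pairs. So $M$ is real, by Proposition \ref{dictionary}.

In general, $\nu(M)$ is a limit of reduced divisors supported on $E(\R)$. Since $\nu$ is open, $M$ is a limit of line bundles of the kind just treated. The real locus of $\Pic^{n-1}(\Gamma_H)$ is closed, so $M$ is real.
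\end{proof}

\section{Real Brill-Noether Theory}\label{BN section}

\subsection{Brill-Noether Loci}
Let $\Gamma$ be a smooth CM curve. For a partition $\lambda$, put
$$W^\lambda=\{M\in\Pic^{n-1}(\Gamma): h^0\big(M((j-\lambda_j)P)\big)\geq j\ \text{ for all }j\geq 1\}.$$
This is the set of $M$ with $\lambda(M)\supseteq\lambda$. If $\lambda$ is the rectangle with $r+1$ rows and $n-d+r$ columns, then twisting by $(d-n+1)P$ identifies $W^\lambda$ with $W^r_d$.

We give $W^\lambda$ its usual scheme structure as a degeneracy locus. Every component has dimension at least $n-|\lambda|$. If $|\lambda|=n$ and $W^\lambda$ is finite, then the formula of Kempf and Laksov \cite{KL} (compare \cite[Chapter VII]{ACGH}) gives
\begin{equation}\label{length}
\operatorname{length}W^\lambda=n!\,\det\Big(\frac{1}{(\lambda_i+j-i)!}\Big)=f^\lambda.
\end{equation}

By Proposition \ref{positions}, we always have $|\lambda(M)|\leq n$, with equality exactly when $\nu(M)=n[o]$. So we have an equality of finite sets
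\begin{equation}\label{collision fiber}
\nu^{-1}(n[o])=\coprod_{|\lambda|=n}W^\lambda.
\end{equation}
In other words, the solutions of the zero-dimensional Brill-Noether problems are the states in which all the particles collide at $o$. On a hyperbolic curve they are real, by Theorem \ref{bundles}. To see that they are distinct, we let the curve vary.

\subsection{Colliding Particles}
The rational CM space is the variety of pairs $(X,Y)$ of $n\times n$ matrices such that $[X,Y]+\Id$ has rank one, taken up to simultaneous conjugation. Let $\Omega$ be the reduced subvariety on which $X$ is nilpotent. Conjugating matrix entries gives it a real structure. The following is due to Wilson.

\begin{thm}[{\cite[Sections 6 and 7]{Wi}; see also \cite{FG}}]\label{wilson}
The variety $\Omega$ is a disjoint union of Schubert cells $\Omega_\lambda\cong\C^n$, one for each partition $\lambda$ of $n$. The map $\Omega_\lambda\to B$ given by $\det(k-Y)$ is finite of degree $f^\lambda$.
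\end{thm}

We attach a CM pair on $E$ to each $(X,Y)\in\Omega$. Let $V_X$ be the bundle whose sections are the vector-valued functions with $f(z+\ell)=e^{\eta(\ell)X}f(z)$. It is an iterated extension of trivial line bundles. Regard $\phi(x,z)=\Phi(x,z)-1/x$ as a power series in $x$, and put
$$A(z)=Y+\phi(\ad X,z)\big([X,Y]+\Id\big),\qquad L_{X,Y}=A-\zeta.$$
The series terminates because $X$ is nilpotent. By \eqref{Phi},
$$\phi(x,z+\ell)=e^{\eta(\ell)x}\phi(x,z)+\frac{e^{\eta(\ell)x}-1}{x},$$
and it follows that $A(z+\ell)=e^{\eta(\ell)\ad X}A(z)+\eta(\ell)$. At $z=0$ the function $A$ has a simple pole with residue $[X,Y]+\Id$. So $(V_X,L_{X,Y})$ is a CM pair. Let $h(X,Y)\in B$ be its spectral polynomial.

\begin{prop}\label{collisions}
\mbox{}
\begin{enumerate}
\item Distinct points of $\Omega$ give nonisomorphic CM pairs.
\item The map $h:\Omega\to B$ is finite and flat of degree $\sum_{|\lambda|=n}f^\lambda$.
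\end{enumerate}
\end{prop}

\begin{proof}
(1) An isomorphism $V_X\to V_{X'}$ is an entire matrix function with $g(z+\ell)=e^{\eta(\ell)N}g(z)$, where $N$ is the nilpotent operator $g\mapsto X'g-gX$. Let $j$ be maximal with $N^jg\neq 0$. Then $N^jg$ is periodic, so it is a constant $c$. If $j\geq 1$, the entire function $N^{j-1}g$ would change by $\eta(\ell)c$ under translation by $\ell$, which is impossible. So $g$ is constant and conjugates $X$ to $X'$. If $g$ also intertwines the Higgs fields, then it intertwines their residues. The formula for $A$ then shows that it conjugates $Y$ to $Y'$.

(2) Give $X$ and $z$ the weight $-1$, give $Y$ and $k$ the weight $1$, and give the Weierstrass invariants $g_2$ and $g_3$ the weights $4$ and $6$. The Laurent coefficients of $\sigma$ and $\phi$ are polynomials in $g_2,g_3$. The series $\sigma(z)$ is homogeneous of weight $-1$, and $A(z)$ is homogeneous of weight $1$. By \eqref{recover}, $h(X,Y)(k)$ is then a homogeneous polynomial of weight $n$ in $k,X,Y,g_2,g_3$. For $g_2=g_3=0$ we have $\sigma=z$ and $\phi=1/z$, and this polynomial reduces to $\det(k-Y)$.

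Consequently, for our fixed lattice, the coefficient $h_j$ of $k^{n-j}$ in $h$ equals the corresponding coefficient $\chi_j$ of $\det(k-Y)$, plus terms of weight less than $j$ in $(X,Y)$. Each ring $\C[\Omega_\lambda]$ is graded by the weight in $(X,Y)$. By Theorem \ref{wilson} it is regular and finite over $\C[\chi_1,\dots,\chi_n]$, so it is a free module with a homogeneous basis of $f^\lambda$ elements. Induction on the weight shows that the same elements form a basis over $\C[h_1,\dots,h_n]$.
\end{proof}

\subsection{Reality and Transversality}

\begin{thm}\label{main}
Let $\Gamma_H$ be a hyperbolic CM curve of genus $n$.
\begin{enumerate}
\item For every partition $\lambda$ of $n$, the scheme $W^\lambda$ is reduced and consists of $f^\lambda$ real points.
\item If $r\geq 0$ and $n=(r+1)(n-d+r)$, then $\Gamma_H$ has exactly $n!\prod_{i=0}^r i!/(n-d+r+i)!$ linear series of degree $d$ and dimension $r$. All of them are complete and real.
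\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{collision fiber} and Theorem \ref{bundles}, all points of the $W^\lambda$ are real.

Let $H'$ be any hyperbolic polynomial. By Propositions \ref{dictionary}, \ref{positions} and \ref{collisions}, the construction above gives an injection
$$h^{-1}(H')\hookrightarrow\nu^{-1}(n[o])\subset\Pic^{n-1}(\Gamma_{H'})$$
which commutes with conjugation. Its image consists of real points. So every point of $h^{-1}(H')$ is real. The hyperbolic polynomials form an open subset of $B(\R)$, and $\Omega$ is smooth of dimension $n$. Lemma \ref{unramified} therefore shows that $h$ is unramified over $H$.

By Proposition \ref{collisions}, the fiber $h^{-1}(H)$ has exactly $\sum f^\lambda$ points. So the set \eqref{collision fiber} has at least this many points. By \eqref{length}, this number is also the sum of the lengths of the schemes $W^\lambda$. Hence each of them is reduced, which proves (1).

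For (2), take $\lambda$ rectangular. The hook length formula gives the stated number. A point $M$ of $W^\lambda$ has $\lambda(M)=\lambda$, so the corresponding bundle of degree $d$ has exactly $r+1$ independent sections. Thus every series is the complete series of a real line bundle.
\end{proof}

Recall that a smooth real curve is \emph{dividing} if its real locus disconnects it.

\begin{corollary}\label{positive dim}
Let $\Gamma_H$ be hyperbolic and let $|\lambda|\leq n$. Every irreducible component of $W^\lambda$ has dimension $n-|\lambda|$, and its real points are Zariski dense. If $|\lambda|=n-1$, then the normalization of each component is a dividing curve.
\end{corollary}

\begin{proof}
The finite map $\nu$ sends a component $Z$ into $|\lambda|[o]+\Sym^{n-|\lambda|}E$. Since $\dim Z\geq n-|\lambda|$, equality holds and $Z$ maps onto this variety. The divisors supported on $E(\R)$ are Zariski dense in it, and their preimages are real by Theorem \ref{bundles}.

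If $|\lambda|=n-1$, we obtain a nonconstant real map from the normalization of $Z$ to $E$. All but finitely many points over $E(\R)$ are real, and hence all are, by continuity. So the real locus is the preimage of $E(\R)$, which disconnects $E$.
\end{proof}

\subsection{Examples over the Rationals}

\begin{corollary}\label{example}
Let $E$ be the curve $\wp'^2=4\wp^3-4\wp$, and let $H(\xi)=\prod_{j=1}^n(\xi-8nj)$. Then $\Gamma_H$ is a hyperbolic curve of genus $n$ defined over $\Q$. Whenever $n=(r+1)(n-d+r)$, the scheme $W^r_d(\Gamma_H)$ is the spectrum of a product of totally real number fields.
\end{corollary}

\begin{proof}
For $z\in C_1$ we have $-1\leq\wp(z)\leq 0$ and $|\wp'(z)|\leq 2$. Moreover $\wp''=6\wp^2-2$. The series $m(t)=2(1-2t)^{-2}$ has $m(0)=2$ and $m'(0)=8$, and $m''=12m^2$ dominates $6m^2+2$ coefficientwise. By induction, $m(t)$ majorizes the Taylor series of $\wp(z-t)$.

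Write \eqref{R formula} as $R_H=H+\sum_{j\geq 1}a_j(z)H^{(j)}$. With $t$ in place of $\del_\xi$, the exponent in \eqref{R formula} is majorized by the second antiderivative of $m$. At $t=1/4$ this is at most $\frac12t^2m(t)=\frac14$. Hence
$$\sum_{j\geq 1}|a_j(z)|\,4^{-j}\leq e^{1/4}-1<1.$$
Each of the points $\xi=8n(l+\frac12)$, for $0\leq l\leq n$, is at distance at least $4n$ from the roots of $H$. So $|H^{(j)}(\xi)|\leq 4^{-j}|H(\xi)|$ there. It follows that the real polynomial $R_H(z,\cdot)$ has the same sign as $H$ at these $n+1$ points. The signs alternate, so $H$ is hyperbolic.

The coefficients of $R_H$ lie in $\Q[\wp,\wp']$, so $\Gamma_H$ and $W^r_d(\Gamma_H)$ are defined over $\Q$. By Theorem \ref{main}, the latter is a finite reduced scheme all of whose complex points are real.
\end{proof}

\begin{thebibliography}{MTV4}

\bibitem[ABFS]{ABFS} E. Arbarello, A. Bruno, G. Farkas and G. Sacc\`a, Explicit Brill-Noether-Petri general curves, \emph{Comment. Math. Helv.} 91 (2016), 477--491.

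\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves}, Vol. I, Springer, 1985.

\bibitem[BFV]{BFV} V. Buchstaber, G. Felder and A. Veselov, Elliptic Dunkl operators, root systems, and functional equations, \emph{Duke Math. J.} 76 (1994), 885--911.

\bibitem[BN]{BN} D. Ben-Zvi and T. Nevins, Flows of Calogero-Moser systems, \emph{Int. Math. Res. Not.} (2007).

\bibitem[BV]{BV} C. Birkenhake and P. Vanhaecke, The vanishing of the theta function in the KP direction: a geometric approach, \emph{Compositio Math.} 135 (2003), 323--330.

\bibitem[CC]{CC} F. Cools and M. Coppens, Linear pencils on graphs and on real curves, arXiv:1006.1770.

\bibitem[Ch]{Ch} O. Chalykh, Quantum Lax pairs via Dunkl and Cherednik operators, \emph{Comm. Math. Phys.} 369 (2019), 261--316.

\bibitem[DP]{DP} E. D'Hoker and D. H. Phong, Calogero-Moser systems in $SU(N)$ Seiberg-Witten theory, \emph{Nuclear Phys. B} 513 (1998), 405--444.

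\bibitem[EFMV]{EFMV} P. Etingof, G. Felder, X. Ma and A. Veselov, On elliptic Calogero-Moser systems for complex crystallographic reflection groups, \emph{J. Algebra} 329 (2011), 107--129.

\bibitem[EG]{EG} A. Eremenko and A. Gabrielov, Rational functions with real critical points and the B. and M. Shapiro conjecture in real enumerative geometry, \emph{Ann. of Math.} 155 (2002), 105--129.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, Divisors on general curves and cuspidal rational curves, \emph{Invent. Math.} 74 (1983), 371--418.

\bibitem[ESS]{ESS} T. Ekedahl, B. Shapiro and M. Shapiro, First steps towards total reality of meromorphic functions, \emph{Mosc. Math. J.} 6 (2006), 95--106.

\bibitem[FG]{FG} M. Finkelberg and V. Ginzburg, Calogero-Moser space and Kostka polynomials, \emph{Adv. Math.} 172 (2002), 137--150.

\bibitem[FT]{FT} G. Farkas and N. Tarasca, Du Val curves and the pointed Brill-Noether theorem, \emph{Selecta Math.} 23 (2017), 2243--2259.

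\bibitem[HY]{HY} E. Horozov and M. Yakimov, The real loci of the Calogero-Moser spaces and the Shapiro-Shapiro conjecture, arXiv:0710.5291.

\bibitem[KL]{KL} G. Kempf and D. Laksov, The determinantal formula of Schubert calculus, \emph{Acta Math.} 132 (1974), 153--162.

\bibitem[Kr]{Kr} I. Krichever, Elliptic solutions of the Kadomtsev-Petviashvili equation and integrable systems of particles, \emph{Funct. Anal. Appl.} 14 (1980), 282--290.

\bibitem[KS]{KS} M. Kummer and E. Shamovich, Real fibered morphisms and Ulrich sheaves, \emph{J. Algebraic Geom.} 29 (2020), 167--198.

\bibitem[MTV1]{MTV1} E. Mukhin, V. Tarasov and A. Varchenko, The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz, \emph{Ann. of Math.} 170 (2009), 863--881.

\bibitem[MTV2]{MTV2} E. Mukhin, V. Tarasov and A. Varchenko, Schubert calculus and representations of the general linear group, \emph{J. Amer. Math. Soc.} 22 (2009), 909--940.

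\bibitem[MTV3]{MTV3} E. Mukhin, V. Tarasov and A. Varchenko, On reality property of Wronski maps, \emph{Confluentes Math.} 1 (2009), 225--247.

\bibitem[MTV4]{MTV4} E. Mukhin, V. Tarasov and A. Varchenko, Reality property of discrete Wronski map with imaginary step, \emph{Lett. Math. Phys.} 100 (2012), 151--160.

\bibitem[Os]{Os} B. Osserman, Linear series over real and $p$-adic fields, \emph{Proc. Amer. Math. Soc.} 134 (2006), 989--993.

\bibitem[So]{So} F. Sottile, The special Schubert calculus is real, \emph{Electron. Res. Announc. Amer. Math. Soc.} 5 (1999), 35--39.

\bibitem[SW]{SW} G. Segal and G. Wilson, Loop groups and equations of KdV type, \emph{Publ. Math. IH\'ES} 61 (1985), 5--65.

\bibitem[Tr]{Tr} A. Treibich, Rev\^etements tangentiels et condition de Brill-Noether, \emph{C. R. Acad. Sci. Paris S\'er. I} 316 (1993), 815--817.

\bibitem[TV]{TV} A. Treibich and J.-L. Verdier, Solitons elliptiques, in \emph{The Grothendieck Festschrift}, Vol. III, Birkh\"auser, 1990, 437--480.

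\bibitem[Wi]{Wi} G. Wilson, Collisions of Calogero-Moser particles and an adelic Grassmannian, \emph{Invent. Math.} 133 (1998), 1--41.

\end{thebibliography}

\end{document}
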